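# The logarithmic threshold in Littlewood's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Badziahin and Velani that the pairs $(\alpha,\beta)$ with $\liminf q\log q\,\|q\alpha\|\,\|q\beta\|>0$ form a set of Hausdorff dimension $2$. The factor $\log q$ is optimal: for any nondecreasing function of smaller order the dimension is at most $3/2$. We prove both statements for $m\times n$ matrices, where the threshold is the $(m+n-2)$-th power of the logarithm. As a corollary we answer a question of Lê and Vaaler on sums of reciprocals of fractional parts.

## 1. Introduction

Let $\|\cdot\|$ be the distance to the nearest integer, let $\log^*x=\max(1,\log x)$, and put $\Pi_+(q)=\prod_j\max(1,|q_j|)$ for $q\in\mathbb Z^n$. For a nondecreasing $f:[1,\infty)\to[1,\infty)$ define

$$
\mathrm{Mad}_{m,n}(f)=\Big\{\Theta\in\mathbb R^{m\times n}:\ \inf_{q\in\mathbb Z^n\setminus\{0\}} f(\Pi_+(q))\,\Pi_+(q)\prod_{i=1}^m\|\Theta_iq\|>0\Big\},
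$$

where $\Theta_i$ are the rows of $\Theta$. Replacing $\inf$ by $\liminf$ gives the same set. Write $\mathrm{Mad}^s_{m,n}$ when $f=(\log^*)^s$. Littlewood's conjecture says that $\mathrm{Mad}^0_{2,1}$ is empty. Throughout, $\dim$ is Hausdorff dimension.

### Previous results

By Gallagher's theorem [G], $\mathrm{Mad}^s_{2,1}$ has full measure for $s>2$ and is null for $s\le2$. Einsiedler, Katok and Lindenstrauss [EKL] proved $\dim\mathrm{Mad}^0_{2,1}=0$. Bugeaud and Moshchevitin [BM] proved $\dim\mathrm{Mad}^2_{2,1}=2$. Badziahin and Velani [BV, statement L2] conjectured that

$$\dim \mathrm{Mad}^1_{2,1}=2 .$$

They also noted that it was unknown whether $\dim\mathrm{Mad}^s_{2,1}<2$ for $0<s<1$.

The best results towards the conjecture and its higher-dimensional forms are these.

- Badziahin [B] proved full dimension for $(m,n)=(2,1),(1,2)$ with $f(x)\asymp\log x\,\log\log x$.
- Fregoli and Kleinbock [FK] proved full dimension for $(m,n)=(k,1),(1,k)$ with $f(x)\asymp(\log x)^{k-1}\log\log x$, simultaneously for all subvectors.
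- For general matrices, Fregoli [F] proved that $\mathrm{Mad}^{m+n-1}_{m,n}$ is dense.

To my knowledge, it was not known whether $\mathrm{Mad}^1_{2,1}$ is nonempty.

### New results

**Theorem 1.** *For all $m,n\ge1$, the set $\mathrm{Mad}_{m,n}^{m+n-2}$ meets every nonempty open subset of $\mathbb R^{m\times n}$ in a set of dimension $mn$. The same holds for the set of $\Theta$ such that, for all $m',n'$, every $m'\times n'$ submatrix of $\Theta$ or of $\Theta^{\mathsf T}$ lies in $\mathrm{Mad}_{m',n'}^{m'+n'-2}$.*

The case $(m,n)=(2,1)$ is the Badziahin–Velani conjecture. The next theorem shows that the rate cannot be improved at all.

**Theorem 2.** *Let $m+n\ge3$ and let $f:[1,\infty)\to[1,\infty)$ be nondecreasing. If $\liminf_{x\to\infty} f(x)/(\log x)^{m+n-2}=0$, then*

$$\dim\mathrm{Mad}_{m,n}(f)\le mn-\tfrac12 .$$

Thus $\mathrm{Mad}_{m,n}(f)$ has full dimension if and only if $f(x)\gg(\log x)^{m+n-2}$. In particular $\dim\mathrm{Mad}^s_{2,1}\le3/2$ for all $s<1$. It is expected in [BV] that these last sets are empty. That would imply Littlewood's conjecture, and we do not prove it.

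Lê and Vaaler [LV] proved that $\sum_{q\le Q}(\|q\alpha\|\|q\beta\|)^{-1}\gg Q(\log Q)^2$ for all irrational $\alpha,\beta$. They asked whether any pair attains this order.

**Corollary 3.** *For a set of pairs $(\alpha,\beta)$ of dimension $2$,*

$$\sum_{1\le q\le Q}\frac1{\|q\alpha\|\,\|q\beta\|}\ll_{\alpha,\beta}Q(\log^* Q)^2 .$$

*Proof.* Suppose $q\|q\alpha\|\|q\beta\|\ge\phi(q)$ for all $q$, with $\phi:[1,\infty)\to(0,1/4]$ nonincreasing. Widmer [Wi, Corollary 1.2] proved that the sum is then

$$\ll Q\log^2\frac{Q}{\phi(Q)}+\frac Q{\phi(Q)}\log\frac Q{\phi(Q)} .$$

He observed that $\phi=c/\log^*$ would therefore suffice. Theorem 1 supplies such pairs. ∎

### Method

The starting point is the paper of Kleinbock and Neckrasov [KN]. They showed that the Kleinbock–Margulis construction [KM], which builds a Cantor set in a horospherical group and uses mixing to bound the number of discarded tiles, does not need a one-parameter semigroup. They run it along quasi-rays in the expanding cone of diagonal matrices. Countably many rays can be handled at once by Wu's theorem [Wu]. The multiplicative problem, however, involves the entire cone [FK], and so imposes about $\nu^{m+n-2}$ conditions at scale $2^{-\nu}$.

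We split the cone into $mn$ parts, according to which root expands fastest. In each part we merge all conditions of one scale into a single subset of a homogeneous space. This subset is very irregular. But the diagonal matrices involved differ by elements commuting with one copy of $\mathrm{SL}_2(\mathbb R)$, so thickening the subset along that copy changes the bound on its measure only by a constant. The spectral gap of $\mathrm{SL}_2(\mathbb R)$ needs no other regularity. Hence only the total measure of the conditions matters, and their number does not.

The two uses of the spectral gap are modelled on arguments for expander graphs: pruning around faulty vertices [U], and the bound for walks confined to a small set [AKS].

**Notation.** Put $d=m+n$, $r=d-2$, $D=mn$ and $I=[0,1]^{m\times n}$. Implied constants depend only on $m,n$ unless stated otherwise.

## 2. A homogeneous space with a spectral gap

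Write vectors of $\mathbb R^d=\mathbb R^m\times\mathbb R^n$ as $(x,y)=(x',w,y')$, where

$$x'=(x_1,\dots,x_{m-1}),\qquad w=(x_m,y_1),\qquad y'=(y_2,\dots,y_n).$$

Blocks of size zero are omitted. Let $H$ be the group of matrices

$$
h=\begin{pmatrix}1_{m-1}&\xi&\zeta\\0&g&g\eta\\0&0&1_{n-1}\end{pmatrix},\qquad g\in \mathrm{SL}_2(\mathbb R),
$$

with arbitrary real blocks $\xi,\eta,\zeta$. Thus

$$h(x',w,y')=\big(x'+\xi w+\zeta y',\ g(w+\eta y'),\ y'\big).\tag{1}$$

The group $H$ is unimodular and $\Gamma=H\cap\mathrm{SL}_d(\mathbb Z)$ is a lattice in it. Let $\mu$ be the invariant probability measure on $Y=H/\Gamma$. A $\mu$-random point $h\Gamma$ is obtained by choosing $g$ according to Haar measure in a fundamental domain for $\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$, and choosing the entries of $\xi,\eta,\zeta$ independently and uniformly in $[0,1)$.

The group $H$ contains the maps $u(\Theta):(x,y)\mapsto(x+\Theta y,y)$. For $T>0$ define an automorphism of $H$ by

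$$\varphi_T(h)=\operatorname{diag}(T1_m,1_n)^{-1}\,h\,\operatorname{diag}(T1_m,1_n).$$

It divides the upper right $m\times n$ block by $T$ and multiplies the lower left $n\times m$ block by $T$. In particular $\varphi_T(u(\Theta))=u(\Theta/T)$.

Let $L\cong\mathrm{SL}_2(\mathbb R)$ be the subgroup where $\xi,\eta,\zeta$ vanish. Let $K=\mathrm{SO}(2)\subset L$ and $\gamma_T=\operatorname{diag}(T^{1/2},T^{-1/2})\in L$. On $L$ we have $\varphi_T(g)=\gamma_T^{-1}g\gamma_T$. Define orthogonal projections on $L^2(Y)$ by

$$P_T\psi(z)=\int_K\psi(\varphi_T(\kappa)z)\,d\kappa .$$

We use the standard fact that the following unitary representations of $\mathrm{SL}_2(\mathbb R)$ are tempered:

- **(a)** the space $L^2_0(\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z))$ of mean zero functions, because the modular surface has no Laplace spectrum in $(0,1/4)$ [I, Chapter 11];
- **(b)** the restriction of any unitary representation of $\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^2$ with no nonzero $\mathbb R^2$-fixed vector [HT, Chapter V, §3.3].

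For $K$-fixed unit vectors $v,v'$ in a tempered representation $\pi$, the matrix coefficient is bounded by the Harish-Chandra function [CHH]. So there is an absolute constant $C$ such that

$$|\langle\pi(\gamma_R)v,v'\rangle|\le\lambda=\lambda(R):=CR^{-1/2}\log R\qquad(R\ge2).\tag{2}$$

**Lemma 4.** *For $T>0$ and $R\ge2$, the operator $P_TP_{RT}$ has norm at most $\lambda$ on $L_0^2(Y)$.*

*Proof.* Let $\pi$ be the representation of $H$ on $L^2_0(Y)$. Since $P_T=\pi(\gamma_T)^{-1}P_1\pi(\gamma_T)$, it suffices to bound $Z=P_1\pi(\gamma_R^{-1})P_1$. The elements $\gamma_R$ and $\gamma_R^{-1}$ are conjugate by an element of $K$, so $Z=P_1\pi(\gamma_R)P_1$ is self-adjoint.

Consider the subgroups $V\cong\mathbb R^2$ of $H$ obtained by taking $g=1$, $\zeta=0$, and allowing just one row of $\xi$, or just one column of $\eta$, to be nonzero. Each $V$ is normalized by $L$, and $LV\cong\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^2$. The orthogonal complement $\mathcal H_V$ of the $V$-fixed vectors is $LV$-invariant. By (b) and (2), $Z$ has norm at most $\lambda$ on $\mathcal H_V$.

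The groups $V$ generate the normal subgroup $\{g=1\}$, since their commutators give all $\zeta$. So the space $\mathcal H_0$ of vectors fixed by every $V$ is the representation (a). Hence $Z$ has norm at most $\lambda$ on $\mathcal H_0$ too.

The $Z$-invariant subspaces $\mathcal H_0$ and $\mathcal H_V$ therefore all lie in the spectral subspace of $Z$ for $[-\lambda,\lambda]$. Their closed span is $L^2_0(Y)$. ∎

## 3. From the spectral gap to trees

Let $H^-\subset H$ be the subgroup whose upper right $m\times n$ block vanishes. The map $(h^-,S)\mapsto h^-u(S)$ is a diffeomorphism from $H^-\times\mathbb R^{m\times n}$ onto the open set $\{g_{11}\ne0\}\subset H$. In these coordinates Haar measure on $H$ is the product of a left Haar measure on $H^-$ and Lebesgue measure, because it is invariant under $H^-$ on the left and under every $u(S)$ on the right.

Let $O$ be the set of $h^-\in H^-$ such that all entries of $h^--1_d$ have absolute value at most $1/2$. Then $\varphi_{1/R}(O)\subset O$ for $R\ge1$. Put

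$$W=O\,u(I),\qquad \Omega=KW,\qquad\Omega^*=\Omega\Omega^{-1},\qquad C_0=|\Omega^*|/|W|,$$

where $|\cdot|$ is Haar measure. These three sets are compact, contain the identity and have nonempty interior. They and $C_0$ depend only on $m,n$.

Fix an integer $R\ge2$ and let $\mathcal J=\{0,\dots,R-1\}^{m\times n}$. For bounded upper semicontinuous $\psi\ge0$ on $Y$ define

$$
\mathcal L_T\psi(z)=R^{-D}\sum_{J\in\mathcal J}\psi\big(u(\tfrac J{RT})z\big),\qquad
\mathcal M_T\psi(z)=\max_{h\in\Omega}\psi\big(\varphi_T(h)^{-1}z\big).
$$

Both functions are again bounded and upper semicontinuous. For closed $F$ we have $\mathcal M_T1_F=1_{\varphi_T(\Omega)F}$. Finally put

$$\mathcal A_T\psi(z)=\frac1{|\Omega^*|}\int_{\Omega^*}(P_{RT}\psi)(\varphi_T(h)z)\,dh .$$

This operator is a contraction of $L^2(Y)$ and fixes constants.

**Lemma 5.** *For $\psi$ as above, at every point of $Y$,*

$$\mathcal M_T\mathcal L_T\psi\le C_0\,\mathcal A_T\mathcal M_{RT}\psi.\tag{3}$$

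*For every $\chi\in L^2(Y)$,*

$$\Big\|\mathcal A_T\chi-\int\chi\,d\mu\Big\|_2\le\lambda\|\chi\|_2.\tag{4}$$

*Proof.* Since $K\Omega^*=\Omega^*$, we may replace $P_{RT}$ by $P_TP_{RT}$ in the definition of $\mathcal A_T$. So (4) follows from Lemma 4.

For (3), put $\Psi=P_{RT}\mathcal M_{RT}\psi$. Since $KW=\Omega$,

$$\Psi(\varphi_{RT}(h)z)\ge\psi(z)\qquad(h\in W,\ z\in Y).$$

If $h^-\in O$ and $S=(J+S')/R$ with $J\in\mathcal J$ and $S'\in I$, then

$$\varphi_T\big(h^-u(S)\big)=\varphi_{RT}\big(\varphi_{1/R}(h^-)\,u(S')\big)\,u(\tfrac J{RT}),$$

and $\varphi_{1/R}(h^-)u(S')\in W$. Hence $\Psi(\varphi_T(h^-u(S))z)\ge\psi(u(\frac J{RT})z)$. Integrating over $h^-\in O$ and $S\in I$ gives

$$\mathcal L_T\psi(z)\le\frac1{|W|}\int_W\Psi(\varphi_T(h)z)\,dh .$$

Apply this at the point $\varphi_T(h_1)^{-1}z$, where $h_1\in\Omega$. Since Haar measure is right invariant and $Wh_1^{-1}\subset\Omega^*$, the right side is then at most $C_0\mathcal A_T\mathcal M_{RT}\psi(z)$. ∎

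**Proposition 6 (pruning).** *Let $T_k=R^kT_0$, $\theta=4C_0\lambda$ and $0<\sigma\le\lambda$. Let $E_k\subset Y$ ($k\ge0$) be closed sets with $\mu(\varphi_{T_k}(\Omega)E_k)\le\sigma$. Then there are sets $F_k\supset E_k$ such that:*

1. *$\mu(\varphi_{T_k}(\Omega)F_k)\le2\sigma$;*
2. *if $z\notin F_k$, then $u(J/T_{k+1})z\in F_{k+1}$ for at most $\theta R^D$ values of $J\in\mathcal J$.*

*Proof.* Fix $N$. Put $F_k^N=\varnothing$ for $k>N$. For $k=N,\dots,0$ put

$$G_k^N=\{\mathcal L_{T_k}1_{F^N_{k+1}}>\theta\},\qquad F_k^N=E_k\cup G_k^N .$$

These sets are closed, because $G_k^N$ is a finite union of finite intersections of translates of $F^N_{k+1}$.

We prove property 1 for $F_k^N$ by downward induction. Let $\chi=\mathcal M_{T_{k+1}}1_{F^N_{k+1}}$. The induction hypothesis gives $\int\chi=\|\chi\|_2^2\le2\sigma\le2\lambda$. On $\varphi_{T_k}(\Omega)G_k^N$, inequality (3) gives $\mathcal A_{T_k}\chi>\theta/C_0=4\lambda$, and so $\mathcal A_{T_k}\chi-\int\chi>2\lambda$. By (4) and Chebyshev's inequality,

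$$\mu\big(\varphi_{T_k}(\Omega)G_k^N\big)\le\frac{\lambda^2\cdot2\sigma}{4\lambda^2}=\frac\sigma2 .$$

Adding the contribution of $E_k$ completes the induction.

The sets $F^N_k$ increase with $N$. Their union $F_k$ satisfies property 1. It satisfies property 2 because $\mathcal J$ is finite. ∎

## 4. Boxes

For $a\in\mathbb Z_{\ge0}^m$ and $b\in\mathbb Z_{\ge0}^n$ consider the box

$$B=B(a,b)=\{(x,y):\ |x_i|\le2^{-a_i},\ |y_j|\le2^{b_j}\text{ for all }i,j\}.$$

Write $|a|$ and $|b|$ for the sums of the coordinates. The *weight* and *level* of $B$ are

$$\operatorname{wt}(B)=2^{|b|-|a|},\qquad\nu(B)=\max_ia_i+\max_jb_j .$$

Call $B$ *principal* if $a_m=\max_i a_i$ and $b_1=\max_j b_j$.

The set $\mathbb Z^d_*=\{(x',w,y')\in\mathbb Z^d:(w,y')\ne0\}$ is $\Gamma$-invariant. It contains every integer vector $(p,q)$ with $q\ne0$. For compact $A\subset\mathbb R^d$ put

$$E(A)=\{h\Gamma\in Y:\ h\mathbb Z^d_*\cap A\ne\varnothing\}.$$

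This set is closed, and $hE(A)=E(hA)$ for $h\in H$.

**Lemma 7.** *For every box $B$ and every $t\ge1$, we have $\mu(E(tB))\le(3t)^d\operatorname{wt}(B)$.*

*Proof.* Fix $y'\in\mathbb Z^{n-1}$ with $|y_j|\le t2^{b_j}$ for $j\ge2$. Using (1), we compute the expected number of $(x',w)$ such that $(x',w,y')\in\mathbb Z^d_*$ and $h(x',w,y')\in tB$.

For $(w,y')\neq0$, the vector $\xi w+\zeta y'$ is uniform modulo $\mathbb Z^{m-1}$. So summing over $x'$ and integrating over $\xi,\zeta$ gives the factor $\prod_{i<m}2t2^{-a_i}$.

The remaining sum over $w$ has expectation $(2t2^{-a_m})(2t2^{b_1})$. For $y'\ne0$ this holds because $\eta y'$ is uniform modulo $\mathbb Z^2$. For $y'=0$ it is Siegel's mean value formula in $\mathbb R^2$.

Finally, there are at most $\prod_{j\ge2}3t2^{b_j}$ choices of $y'$. ∎

The next lemma is the reason for the choice of $H$. One thickening suits all principal boxes of a given level.

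**Lemma 8.** *There is $C_1=C_1(m,n)\ge1$ such that, if $B$ is principal of level $\nu$ and $T\ge2^\nu$, then*

$$\varphi_T(h)B\subset C_1T2^{-\nu}B\qquad\text{for all }h\in\Omega^*.$$

*Proof.* The entries of $h\in\Omega^*$ are bounded. Let $(x,y)\in B$ and $(\tilde x,\tilde y)=\varphi_T(h)(x,y)$. The shape of $H$ gives

$$|\tilde x_i|\ll|x_i|+|x_m|+T^{-1}\max_j|y_j|,\qquad|\tilde y_1|\ll T|x_m|+\max_j|y_j|,$$

and $\tilde y_j=y_j$ for $j\ge2$. Now use

$$\max_j|y_j|\le2^{b_1},\qquad T^{-1}2^{b_1}\le2^{-a_m}\le2^{-a_i},\qquad T2^{-a_m}=T2^{-\nu}2^{b_1}.\qquad∎$$

Call $B$ *$\varepsilon$-small* if $\operatorname{wt}(B)\le\varepsilon(1+\nu(B))^{-r}$.

**Lemma 9.** *The principal $\varepsilon$-small boxes of a given level $\nu$ have total weight at most $2\varepsilon$.*

*Proof.* Fix the weight $2^{-e}$. All $d$ coordinates of $(a,b)$ lie in $[0,\nu]$. They satisfy the two independent linear equations $a_m+b_1=\nu$ and $|a|-|b|=e$. So there are at most $(1+\nu)^r$ such boxes. Now sum over the $e$ with $2^{-e}\le\varepsilon(1+\nu)^{-r}$. ∎

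**Lemma 10.** *Let $\varepsilon>0$. If no $\varepsilon$-small box contains a vector $(p+\Theta q,q)$ with $p\in\mathbb Z^m$ and $q\in\mathbb Z^n\setminus\{0\}$, then $\Theta\in\mathrm{Mad}^r_{m,n}$.*

*Proof.* Choose an integer $e_1\ge1$ with $2^{-e_1}(2+e_1+r)^r\le\varepsilon$. Given $q\ne0$, put

$$b_j=\lceil\log_2\max(1,|q_j|)\rceil,\qquad s=|b|,\qquad e=e_1+\lceil r\log_2(1+s)\rceil .$$

Suppose that $\prod_i\|\Theta_iq\|\le2^{-m-s-e}$. Then the numbers $\lfloor-\log_2\|\Theta_iq\|\rfloor\in[1,\infty]$ have sum at least $s+e$. Decreasing them, we obtain integers $a_i\ge0$ with $\|\Theta_iq\|\le2^{-a_i}$ and $|a|=s+e$.

The box $B(a,b)$ contains $(p+\Theta q,q)$ for a suitable $p$. Its weight is $2^{-e}\le2^{-e_1}(1+s)^{-r}$, and its level satisfies

$$1+\nu\le1+2s+e\le(2+e_1+r)(1+s).$$

So it is $\varepsilon$-small, a contradiction.

Since $2^s\le2^n\Pi_+(q)$, we conclude that

$$\Pi_+(q)\prod_i\|\Theta_iq\|>2^{-d-e}\gg_\varepsilon(1+s)^{-r}\gg(\log^*\Pi_+(q))^{-r}.\qquad∎$$

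## 5. Proof of Theorem 1

Fix a cube $Q_0=\Theta_0+T_0^{-1}I$, with $T_0\ge1$, inside the given open set. Fix a large integer $R$, and put $T_k=R^kT_0$ and $\theta=4C_0\lambda$. Subdivide $Q_0$ repeatedly, each cube into $R^D$ equal closed children. A cube of generation $k$ has the form $\Theta_k+T_k^{-1}I$, and we call $\Theta_k$ its *corner*. Its children have corners $\Theta_k+J/T_{k+1}$ with $J\in\mathcal J$.

A *$\vartheta$-tree* is a family of these cubes that contains $Q_0$, is closed under taking parents, and omits at most $\vartheta R^D$ children of each of its members. Its *limit set* consists of the points that lie in a member of every generation. The intersection of a $\vartheta$-tree and a $\vartheta'$-tree is a $(\vartheta+\vartheta')$-tree.

**Step 1: principal boxes.** Let $\mathcal B_k$ be the family of principal $\varepsilon$-small boxes whose level satisfies $T_{k-1}<2^\nu\le T_k$. For $k=0$ we require only $2^\nu\le T_0$. Put $R_*=\max(R,T_0)$. The boxes in $\mathcal B_k$ satisfy $1\le T_k2^{-\nu}\le R_*$, and they have at most $1+\log_2R_*$ different levels. Define the closed sets

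$$E_k=\varphi_{T_k}(\Omega^{-1})\bigcup_{B\in\mathcal B_k}E(B).$$

By Lemmas 8, 7 and 9,

$$\mu\big(\varphi_{T_k}(\Omega)E_k\big)\le\sum_{B\in\mathcal B_k}\mu\big(E(C_1R_*B)\big)\le2\varepsilon\,(3C_1R_*)^d(1+\log_2R_*).\tag{5}$$

This bound does not depend on $k$.

Let $z_0=u(\Theta_0)\Gamma$. The set $\varphi_{T_0}(\Omega)z_0$ has nonempty interior, so we can choose $0<\sigma\le\lambda$ with $2\sigma<\mu(\varphi_{T_0}(\Omega)z_0)$. Then choose $\varepsilon$ so that the right side of (5) is at most $\sigma$. Let $F_k$ be the sets given by Proposition 6. By property 1 and the choice of $\sigma$, we have $z_0\notin F_0$.

Keep $Q_0$. Keep a cube of generation $k\ge1$ if its parent is kept and its corner satisfies $u(\Theta_k)\Gamma\notin F_k$. By property 2, the kept cubes form a $\theta$-tree.

Suppose $\Theta$ lies in a kept cube with corner $\Theta_k$. Then

$$u(\Theta)\Gamma=\varphi_{T_k}(u(S))\,u(\Theta_k)\Gamma\tag{6}$$

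for some $S\in I$, and $u(S)\in\Omega$. Since $u(\Theta_k)\Gamma\notin E_k$, we get $u(\Theta)\Gamma\notin E(B)$ for all $B\in\mathcal B_k$. So if $\Theta$ is in the limit set, no principal $\varepsilon$-small box contains a vector $(p+\Theta q,q)$ with $q\neq0$.

**Step 2: all boxes.** Every box becomes principal after exchanging some $x_i$ with $x_m$ and some $y_j$ with $y_1$. These exchanges preserve weight and level. They correspond to exchanging rows and columns of $\Theta$, which respects the subdivision of cubes.

Apply Step 1 for each of the $mn$ pairs $(i,j)$, intersect the resulting trees, and take the least $\varepsilon$. By Lemma 10 we obtain an $mn\theta$-tree whose limit set lies in $\mathrm{Mad}^r_{m,n}$. Here $mn\theta\ll R^{-1/2}\log R$.

**Step 3: submatrices and dimension.** Apply Step 2 to each submatrix position in $\Theta$ and in $\Theta^{\mathsf T}$, with the same $R$ and the corresponding projection of $Q_0$. A $\vartheta$-tree pulls back to a $\vartheta$-tree under a coordinate projection. For large $R$, the intersection of these finitely many trees is therefore a $\frac12$-tree. Its limit set lies in the set described in the theorem.

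Retain exactly $\lceil R^D/2\rceil$ children of each cube and divide mass equally among them. A set of diameter at most $T_k^{-1}$ then has mass $\ll(R^D/2)^{-k}$. By the mass distribution principle, the limit set has dimension at least $D-\log2/\log R$. Let $R\to\infty$. ∎

## 6. A covering lemma

From now on $r\ge1$. We show that once the total weight at one level is large, the sets $E(B)$ cover most of $Y$.

**Lemma 11.** *For every $\sigma>0$ there is $\Lambda\ge1$ such that, for all large $\nu$,*

$$\mu\Big(\bigcup\big\{E(B):\ B\text{ principal of level }\nu,\ \operatorname{wt}(B)\le\Lambda\nu^{-r}\big\}\Big)\ge1-\sigma .$$

*Proof.* We use the second moment method in the following form. If $X\ge0$ is a random variable with $\mathbb EX>0$, then

$$\|X\|_2\le\mathbb EX+3(\mathbb EX)^{1/2}\quad\Longrightarrow\quad\mathbb P(X=0)\le1-\frac{(\mathbb EX)^2}{\mathbb EX^2}\le\frac6{(\mathbb EX)^{1/2}}.\tag{7}$$

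**Choice of boxes.** If $m\ge2$, put $\tau=1/(n+2)$ and

$$a^0=(1,\dots,1,2),\qquad b^0=(m+1-(n-1)\tau,\tau,\dots,\tau).$$

If $m=1$, put $a^0=(n+1)$ and $b^0=(2,1,\dots,1)$. In both cases rescale so that $a^0_m+b^0_1=1$. Then $|a^0|=|b^0|$, and the following strict inequalities hold:

- all coordinates are positive, $a_i^0<a_m^0$ for $i<m$, and $b^0_j<b^0_1$ for $j\ge2$;
- if $m\ge2$, then $b_1^0-a_m^0>0$, and $b_1^0-a_m^0>2b_j^0$ for $j\ge2$;
- if $m=1$, then $b_1^0-a_m^0<0$.

Fix a small closed ball $\mathcal U\subset\mathbb R^d$ around $(a^0,b^0)$ on which these strict inequalities persist.

Fix $\Lambda$. Let $e$ be the integer with $\frac12\Lambda\nu^{-r}<2^{-e}\le\Lambda\nu^{-r}$, so that $e=o(\nu)$. Let $\mathcal P$ be the set of integer points $(a,b)\in\nu\,\mathcal U$ with $a_m+b_1=\nu$ and $|a|-|b|=e$. These equations can be solved integrally for $b_1$ and one coordinate other than $a_m,b_1$, leaving $r$ coordinates free. Hence for large $\nu$,

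$$\#\mathcal P\gg\nu^r,\qquad 2^{-e}\,\#\mathcal P\gg\Lambda.\tag{8}$$

The corresponding boxes are principal of level $\nu$ and weight $2^{-e}$.

Since $\mu$ is invariant, we may replace every $B=B(a,b)$ by $\tilde B=\gamma_{2^\nu}B$. This replaces the conditions on $w$ by $w\in[-\rho,\rho]^2$, where

$$\rho=2^{\nu/2-a_m}=2^{(b_1-a_m)/2}.$$

With $a'=(a_i)_{i<m}$ and $b'=(b_j)_{j\ge2}$ we have

$$\rho^2\,2^{|b'|-|a'|}=2^{-e}.\tag{9}$$

Let $\mathcal D(b')$ be the set of $y'\in\mathbb Z^{n-1}$ with $2^{b_j-1}<y_j\le2^{b_j}$ for all $j\ge2$. It has $2^{|b'|-(n-1)}$ elements.

Fix $g$. Let $p_\nu(g)$ be the probability, over $\xi,\eta,\zeta$, that $h\Gamma$ lies in none of the sets $E(\tilde B)$ with $(a,b)\in\mathcal P$. We claim that

$$\limsup_{\nu\to\infty}p_\nu(g)\le C(g)\Lambda^{-1/2},\tag{10}$$

where $C(g)$ is continuous and independent of $\Lambda$. By Fatou's lemma this gives $\limsup_\nu\int p_\nu\,dg\le\int\min(1,C(g)\Lambda^{-1/2})\,dg$. The right side tends to $0$ as $\Lambda\to\infty$. So (10) proves the lemma.

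**Proof of (10) for $m\ge2$.** Fix $\eta$ as well. For $(a,b)\in\mathcal P$, consider the integer vectors $(w,y')$ such that

$$w\text{ is primitive},\qquad gw\in(\rho/4,\rho/2]^2,\qquad y'\in\mathcal D(b').$$

As $\nu\to\infty$, both $\rho$ and $\rho2^{-b_j}$ ($j\ge2$) tend to infinity uniformly on $\mathcal P$. Take $\nu$ large in terms of $g$. Primitive vectors have density $6/\pi^2$, so there are $\gg\rho^22^{|b'|}$ such vectors. All of them satisfy $g(w+\eta y')\in[-\rho,\rho]^2$, for every $\eta$ with entries in $[0,1)$.

To each $(a,b)$ and each such $(w,y')$ attach the event

$$\xi w+\zeta y'\in\prod_{i<m}(2^{-a_i-1},2^{-a_i}]\pmod{\mathbb Z^{m-1}}.$$

By (1), this event implies $h\Gamma\in E(\tilde B)$. Its probability is $2^{-|a'|-(m-1)}$. Let $X$ count the events that occur. By (8) and (9), $\mathbb EX\gg\Lambda$.

The vector $(w,y')$ determines $\rho$ and $b'$, and hence $a_m$ and $b$. So two different events with the same vector have different $a'$, and are disjoint. Two different vectors are linearly independent, because $w$ is primitive and $gw$ has positive coordinates. The corresponding values of $\xi w+\zeta y'$ modulo $\mathbb Z^{m-1}$ are then independent. Thus $\mathbb EX^2\le(\mathbb EX)^2+\mathbb EX$, and (7) gives (10).

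**Proof of (10) for $m=1$.** Now $n\ge2$, and $\rho\to0$ uniformly on $\mathcal P$. Let $c_g>0$ be the largest number with $g[-c_g,c_g]^2\subset[-1,1]^2$. A vector $y'\in\mathcal D(b')$ determines the point $(a,b)\in\mathcal P$. Put $s(y')=c_g\rho$, which is less than $1/4$ for large $\nu$.

Let $A(y')$ be the event that both coordinates of $\eta y'$ are within $s(y')$ of an integer. It implies $h\Gamma\in E(\tilde B)$, and its probability is $4s(y')^2$. Let $X$ count the events that occur. By (8) and (9), $\mathbb EX\gg c_g^2\Lambda$.

Events attached to nonproportional vectors are independent. For proportional vectors write $y'=ky_0$ and $y''=ly_0$, with $y_0$ integral and $k,l$ coprime positive integers. We use the classical overlap estimate

$$\operatorname{Leb}\{t\in\mathbb R/\mathbb Z:\ \|kt\|\le s,\ \|lt\|\le s'\}\le4ss'+2\min(s/k,s'/l).$$

To see it, note that the differences $i/k-j/l$ run once through $\frac1{kl}\mathbb Z/\mathbb Z$. So the left side is at most $\sum_{j\in\mathbb Z}\Phi(j/kl)$, where $\Phi=1_{[-s/k,s/k]}*1_{[-s'/l,s'/l]}$. The function $\Phi$ is even and nonincreasing on $[0,\infty)$, so this sum is at most $kl\int\Phi+\Phi(0)$, as required.

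Since $\eta y_0$ is uniform on $\mathbb R^2/\mathbb Z^2$, the estimate gives

$$\mathbb P\big(A(y')\cap A(y'')\big)^{1/2}\le\big(\mathbb P(A(y'))\,\mathbb P(A(y''))\big)^{1/2}+2\min\big(s(y')/k,\,s(y'')/l\big).$$

Apply the triangle inequality in $\ell^2$ over all ordered pairs $(y',y'')$. We obtain $\|X\|_2\le\mathbb EX+\Sigma^{1/2}$, where $\Sigma$ is the sum of the squares of the last term over proportional pairs. By symmetry we may assume $l\le k$ at the cost of a factor $2$, so

$$\Sigma\le2\sum_{y'}\sum_{k\mid y'}\sum_{l\le k}\frac{4s(y')^2}{k^2}=2\sum_{y'}\mathbb P(A(y'))\sum_{k\mid y'}\frac1k .$$

On each $\mathcal D(b')$ the probability $\mathbb P(A(y'))$ is constant, and the proportion of vectors divisible by $k$ is at most $2/k$. Hence $\Sigma\le4\sum_kk^{-2}\,\mathbb EX\le9\,\mathbb EX$. Now (7) gives (10). ∎

## 7. Proof of Theorem 2

For $c>0$, let $\mathcal X$ be the set of $\Theta\in I$ for which the infimum defining $\mathrm{Mad}_{m,n}(f)$ is at least $c$. Countably many integer translates of such sets cover $\mathrm{Mad}_{m,n}(f)$. So it suffices to show that $\dim\mathcal X\le D-\frac12$.

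Fix $0<\delta<1$ and $R=2^\ell$ so large that $2\lambda<1$. Put $T_k=R^k$ and subdivide $I$ as in Section 5. Let $Z_k\subset Y$ be the finite set of points $u(\Theta_k)\Gamma$, where $\Theta_k$ is the corner of a cube of generation $k$ that meets $\mathcal X$. Let $\Lambda$ be given by Lemma 11 with $\sigma=\lambda^2$.

**Claim.** *There are infinitely many $N$ such that*

$$\mu\big(\varphi_{T_k}(\Omega)Z_k\big)\le\lambda^2\qquad\text{for all }\delta N\le k\le N.\tag{11}$$

Let $N$ be large and suppose that (11) fails for some $k$. By Lemma 11, $\varphi_{T_k}(\Omega)Z_k$ meets $E(B)$ for some principal box $B=B(a,b)$ of level $\nu=\ell k$ and weight at most $\Lambda\nu^{-r}\le1$. By (6) and Lemma 8, there is $\Theta\in\mathcal X$ with

$$u(\Theta)\Gamma\in\varphi_{T_k}(\Omega^*)E(B)\subset E(C_1B).$$

So $(p+\Theta q,q)\in C_1B$ for some $(p,q)\in\mathbb Z^d_*$.

We check that $q\ne0$. Since $ma_m\ge|a|\ge|b|\ge b_1$, we have $a_m\ge\nu/(m+1)$. Hence $C_12^{-a_m}<1$ for large $N$. If $q=0$, this forces $p_m=0$, contrary to the definition of $\mathbb Z^d_*$.

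Now $\Pi_+(q)\le C_1^n2^{|b|}\le X_N:=C_1^nR^{nN}$. Therefore

$$c\le f(\Pi_+(q))\,\Pi_+(q)\prod_i\|\Theta_iq\|\le C_1^d\Lambda\,\frac{f(X_N)}{(\delta N)^r}.$$

Since $f$ is nondecreasing and $(X_N)$ is a geometric progression, the hypothesis on $f$ gives $\liminf_N f(X_N)/N^r=0$. So the last inequality fails for infinitely many $N$. This proves the claim.

Fix $N$ satisfying (11). Define

$$\psi_N=1_{Z_N},\qquad\psi_k=1_{Z_k}\,\mathcal L_{T_k}\psi_{k+1}\quad(0\le k<N),\qquad\chi_k=\mathcal M_{T_k}\psi_k .$$

Let $\mathcal N_N$ be the number of cubes of generation $N$ that meet $\mathcal X$. All ancestors of such a cube also meet $\mathcal X$, so $\psi_0(\Gamma)\ge R^{-DN}\mathcal N_N$. Also $\chi_0\ge\psi_0(\Gamma)$ on the subset $\Omega\Gamma$ of $Y$, which has positive measure. Hence

$$\mathcal N_N\ll R^{DN}\|\chi_0\|_2 .$$

By (3),

$$\chi_k\le C_0\,1_{\varphi_{T_k}(\Omega)Z_k}\,\mathcal A_{T_k}\chi_{k+1}.$$

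In particular $\|\chi_k\|_2\le C_0\|\chi_{k+1}\|_2$ for every $k<N$. For $\delta N\le k<N$, (4) and (11) give the better bound

$$\|\chi_k\|_2\le C_0\Big(\lambda\int\chi_{k+1}\,d\mu+\lambda\|\chi_{k+1}\|_2\Big)\le2C_0\lambda\|\chi_{k+1}\|_2 .$$

Since $\|\chi_N\|_2\le1$, we obtain

$$\mathcal N_N\ll_R\big(R^D\,C_0\,(2\lambda)^{1-\delta}\big)^N$$

for infinitely many $N$. The cubes counted by $\mathcal N_N$ have side $R^{-N}$ and cover $\mathcal X$. Thus

$$\dim\mathcal X\le D+\frac{\log C_0+(1-\delta)\log(2\lambda(R))}{\log R}.$$

By (2), $\log\lambda(R)/\log R\to-\frac12$. Letting $R\to\infty$ and then $\delta\to0$ gives $\dim\mathcal X\le D-\frac12$. ∎

## References

[AKS] M. Ajtai, J. Komlós, E. Szemerédi, *Deterministic simulation in LOGSPACE*, Proc. 19th ACM STOC (1987), 132–140.

[B] D. Badziahin, *On multiplicatively badly approximable numbers*, Mathematika 59 (2013), 31–55.

[BV] D. Badziahin, S. Velani, *Multiplicatively badly approximable numbers and generalised Cantor sets*, Adv. Math. 228 (2011), 2766–2796.

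[BM] Y. Bugeaud, N. Moshchevitin, *Badly approximable numbers and Littlewood-type problems*, Math. Proc. Cambridge Philos. Soc. 150 (2011), 215–226.

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988), 97–110.

[EKL] M. Einsiedler, A. Katok, E. Lindenstrauss, *Invariant measures and the set of exceptions to Littlewood's conjecture*, Ann. of Math. 164 (2006), 513–560.

[F] R. Fregoli, *Multiplicatively badly approximable matrices up to logarithmic factors*, arXiv:2003.07185.

[FK] R. Fregoli, D. Kleinbock, *On multiplicatively badly approximable vectors*, arXiv:2211.04523.

[G] P. Gallagher, *Metric simultaneous Diophantine approximation*, J. London Math. Soc. 37 (1962), 387–390.

[HT] R. Howe, E.-C. Tan, *Non-Abelian Harmonic Analysis*, Springer, 1992.

[I] H. Iwaniec, *Spectral Methods of Automorphic Forms*, 2nd ed., Amer. Math. Soc., 2002.

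[KM] D. Kleinbock, G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. (2) 171 (1996), 141–172.

[KN] D. Kleinbock, V. Neckrasov, *Bounded trajectories of quasi-rays on homogeneous spaces and Diophantine approximation with weight functions*, arXiv:2607.17021.

[LV] T. H. Lê, J. D. Vaaler, *Sums of products of fractional parts*, Proc. London Math. Soc. 111 (2015); arXiv:1309.1506.

[U] E. Upfal, *Tolerating a linear number of faults in networks of bounded degree*, Inform. and Comput. 115 (1994), 312–320.

[Wi] M. Widmer, *Asymptotic Diophantine approximation: the multiplicative case*, Ramanujan J. 43 (2017); arXiv:1407.0427.

[Wu] C. Wu, *$\mathbf{Bad}(\mathbf r;\mathbf s)$ is hyperplane absolute winning*, arXiv:2609.22016.
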